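\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\boldsymbol e}
\newcommand{\loc}[1]{[\![#1]\!]}

\begin{document}
\title[Lifespan of small sound waves]{Long time existence and breakdown for the one-dimensional Euler equations with variable entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract}. We study the lifespan of Sobolev perturbations of size $\e$ of a gas at rest on the line, for an arbitrary smooth entropy profile with bounded derivatives. If the profile is nearly constant on arbitrarily long intervals, the lifespan is of order $1/\e$, as for an isentropic gas. For every other profile, periodic or not, it is at least $\e^{-2+\delta}$ for all $\delta>0$. The exponent $2$ is optimal: for a class of periodic and random profiles, we construct solutions which break down within a time $O(\e^{-2}\log^2(1/\e))$.

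\tableofcontents

\section{Introduction}

\subsection{The general setting}

In the Lagrangian mass coordinate $x\in\R$, smooth flows of a polytropic gas obey
\begin{equation}\label{euler}
\p_tv-\p_xu=0,\qquad \p_tu+\p_xp=0,\qquad p=e^{S(x)}v^{-\gamma}.
\end{equation}
Here $v$ is the specific volume, $u$ the velocity, $p$ the pressure, and $\gamma>1$. The entropy $S$ does not depend on time. Throughout the paper it is bounded together with all its derivatives. Every such profile carries the state of rest $p=1$, $u=0$. We ask how long its small perturbations remain smooth.

When $S$ is constant, a compression of size $\e$ breaks after a time of order $1/\e$, see Lax \cite{Lax}. This was extended to small localized perturbations of constant states of larger systems in \cite{John,Liu}. For entropy profiles of arbitrary size, the results of \cite{Chen,CYZ,CPZ} give breakdown once the compression exceeds a threshold which depends on $S$.

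Below this threshold, reflections off the entropy profile compete with steepening. Their effect was studied on asymptotic models in \cite{MRS,HS}, and Temple and Young \cite{TY} constructed exact shock-free solutions which are periodic in space and time. On the line, LeVeque and Yong \cite{LY} found by computation and formal homogenization that pulses in a periodic medium evolve into solitary waves instead of shocks, see also \cite{KL}. Ketcheson and Russo \cite{KR} obtained the same picture for \eqref{euler}. They asked whether periodicity is essential \cite[Section 5]{KR}, and their computations indicate that shocks are also inhibited by randomly modulated profiles. We refer to \cite{FGN} for an asymptotic study of nonlinear waves in a random medium.

To our knowledge, the best lower bound in the literature for the lifespan of general small solutions on the line is the bound $c/\e$ of the hyperbolic theory. The purpose of this paper is to characterize the profiles for which it can be improved, and to find the optimal exponent.

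\subsection{The main results}

For an integer $k\ge5$, let $T_k(\e)$ be the infimum of the maximal forward existence times of the $H^k$ solutions of \eqref{euler} whose data satisfy
\begin{equation}\label{data}
\|(p-1,u)|_{t=0}\|_{H^k(\R)}\le\e .
\end{equation}
We say that $S$ is \emph{uniformly non-constant} if
\begin{equation}\label{UN}
\inf_{x\in\R}\int_x^{x+L}|S'|^2>0\qquad\text{for some }L>0 .
\end{equation}

\begin{theorem}\label{thm1}
Let $k\ge5$.
\begin{enumerate}
\item[(i)] Assume \eqref{UN}. For every $\delta\in(0,1)$ there is $\e_0>0$ such that
\[
T_k(\e)\ge\e^{-2+\delta}\qquad\text{for }0<\e\le\e_0 .
\]
The solutions with data \eqref{data} satisfy $\|(p-1,u)(t)\|_{W^{1,\infty}}\le\e^{1-\delta}$ for $0\le t\le\e^{-2+\delta}$.
\item[(ii)] If \eqref{UN} fails, there is $C>0$ such that $C^{-1}\e^{-1}\le T_k(\e)\le C\e^{-1}$ for all small $\e$.
\end{enumerate}
\end{theorem}

For the second result, we describe the profile by the inverse impedance $\sigma$, regarded as a function of the travel time $y$:
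\begin{equation}\label{travel}
\sigma=\bigl(\gamma^{-1}e^{S/\gamma}\bigr)^{1/2},\qquad y=\int_0^x\sigma\,dx .
\end{equation}
The function $\sigma(y)$ determines $S(x)$, and one is periodic if and only if the other is.

\begin{theorem}\label{thm2}
Let $\sigma_0\not\equiv1$ be a smooth positive function equal to $1$ outside $(0,1)$. For $\varpi>1$, let $\sigma_\varpi$ be the $\varpi$-periodic extension of $\sigma_0|_{[0,\varpi]}$. For all but countably many $\varpi$, the following holds. If $\sigma=\sigma_\varpi$, or more generally if $\sigma$ agrees with translates of $\sigma_\varpi$ on arbitrarily long intervals, then for every $k\ge5$ and all small $\e$,
\[
T_k(\e)\le C_k\,\e^{-2}\log^2(1/\e).
\]
The data which break down are smooth and compactly supported.
\end{theorem}

\begin{remark}
Condition \eqref{UN} holds for every non-constant periodic or almost periodic profile. No smallness or Diophantine condition is needed. It also holds if each cell $[j\varpi,(j+1)\varpi]$ contains a bump drawn independently, with a fixed law, from a finite list of functions like $\sigma_0$. Such a medium almost surely contains arbitrarily long runs of one bump. Hence, for all but countably many $\varpi$, almost surely
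\[
\lim_{\e\to0}\frac{\log T_k(\e)}{\log(1/\e)}=2 .
\]
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1}(i) only uses the form \eqref{sym} of the equations. It therefore applies to general pressure laws, and to the elastic system of \cite{LY} when its coefficients have bounded derivatives and the impedance is uniformly non-constant.
\end{remark}

\begin{remark}
We do not know whether the factor $\e^\delta$ can be removed, nor whether the upper bound holds for every profile satisfying \eqref{UN}. The data in Theorem \ref{thm2} are long wave trains. They rule out small data global existence in $H^k$, but not for the localized pulses computed in \cite{LY,KR}.
\end{remark}

\subsection{Main ideas of the proof}

The energy method bounds the cubic terms by $\e^3T$ on a time interval of length $T$. We shall replace this by $\e^3\sqrt T$, up to a small power of $\e$.

For dispersive systems with constant coefficients and quadratic resonances, one can symmetrize, apply a normal form away from the resonances, and use a transversality property near them, see \cite{DIPP,SX}. A general profile has no dispersion relation, and its linear waves may be localized by the disorder. We therefore decompose in \emph{time} frequencies, which are preserved by any stationary medium, and we obtain transversality from local balance laws.

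{\it (1) High frequencies.} A wave of large frequency $\lambda$ splits into two parts, which travel with velocities close to $\pm(1+m(y)/(2\lambda^2))^{-1}$. Condition \eqref{UN} says that $m$ is bounded below. In a resonant triple the largest frequency is at least about twice the smallest one, so two of the three waves have different velocities.

{\it (2) Low frequencies.} We do not describe their dynamics. We only show that reflections force the energy at frequencies below $\mu$ to move with speed at most $1-c\mu^{-2}$. The interactions among these frequencies conserve energy, and are absorbed in the density.

{\it (3) Bilinear estimates.} Two balance laws with separated velocities give a space-time $L^2$ bound for the product of the two waves. This is the div-curl, or interaction Morawetz, argument of \cite{PV,WZ,IT}. As in \cite{IT}, we apply it directly to the nonlinear solution. The Cauchy--Schwarz inequality then gives the factor $\sqrt T$.

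{\it (4) Breakdown.} In a periodic medium, some Bloch waves stay in phase with a characteristic. A train of such waves, with amplitude $a$ and length $\ell$, has norm $a\sqrt\ell$ and brings nearby characteristics closer by a factor $e^{-ca\ell}$. When $a\ell$ is a large multiple of $\log(1/a)$, this turns a very small perturbation into a singularity.

\section{Preliminary}

\subsection{Definitions and notations}

Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $\gamma$, $k$, $\delta$ and the profile. They do not depend on $\e$, on the time $T\ge1$, or on the frequencies. Our functions depend on $(t,y)\in\R^2$. Fourier multipliers act in $t$ only, with $D_t=-i\p_t$. The \emph{spectrum} of a function is the support of its Fourier transform in $t$. We set
\[
\|f\|_X=\sup_{t\in\R}\|f(t)\|_{L^2_y},\qquad \Theta(t)=(1+t^2/T^2)^{-1},\qquad L^r_\Theta=L^r(\R^2,\Theta\,dt\,dy).
\]
We write $O_X(A)$ for a function whose norm in $X$ is $O(A)$.

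The symbol $\cL(f_1,\dots,f_j)$ denotes any function whose modulus is at most
\[
\int_{\R^j}|f_1(t+h_1,y)|\cdots|f_j(t+h_j,y)|\,d\pi(h),
\]
where $\pi$ is a positive measure, independent of $(t,y)$, with $\int(1+|h|)^{10}d\pi\lesssim1$. Products and compositions of such expressions have the same form.

\subsection{Frequency decomposition in time}

Let $q=101/100$. \emph{Frequencies} are the numbers $1,q,q^2,\dots$. Let $\varphi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-q,q]$. We define
\[
\Pi_{\le\lambda}=\varphi(D_t/\lambda),\qquad \Pi_1=\Pi_{\le1},\qquad \Pi_\lambda=\Pi_{\le\lambda}-\Pi_{\le\lambda/q}\quad(\lambda>1),
\]
and $f_\lambda=\Pi_\lambda f$, $f_{\le\lambda}=\Pi_{\le\lambda}f$, $f_{<\lambda}=\sum_{\mu<\lambda}f_\mu$, $f_{\ll\lambda}=\sum_{\mu\le\lambda/4}f_\mu$. For $\lambda>1$, the spectrum of $f_\lambda$ lies in $\{\lambda/q\le|\tau|\le q\lambda\}$. A symbol of order $j$ in $\tau$, with bounds uniform in $y$, maps $f_\lambda$ to $\lambda^j\cL(f_\lambda)$.

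Let $\rho_0\ge0$ be a nonzero even Schwartz function with spectrum in $[-\frac1{10},\frac1{10}]$, and let $\rho=\rho_0*(1+t^2)^{-2}$. Then
\begin{equation}\label{rho}
\rho\sim(1+t^2)^{-2},\qquad \rho(t+h)\le(1+|h|)^4\rho(t),\qquad|\rho'|\le4\rho,\qquad\rho*\Theta\lesssim\Theta .
\end{equation}
We measure local sizes by
\[
\loc f=(\rho*|f|^2)^{1/2},
\]
where the convolution is in $t$.

\begin{lemma}\label{lemLP}
\begin{enumerate}
\item One has $\loc{\cL(f)}\lesssim\loc f$. If $\zeta\in C_c^\infty(\R)$ and $\lambda\ge1$, then
\[
\loc{\zeta(D_t/\lambda)f}\le(\sup|\zeta|+C_\zeta\lambda^{-1})\loc f .
\]
\item If $f_3$ has spectrum in $[-q\mu,q\mu]$, with $\mu\ge1$, then
\[
\|\cL(f_1,f_2,f_3)\|_{L^1_\Theta}\lesssim (T\mu)^{1/2}\,\|f_2\|_X\,\bigl\|\loc{f_1}\loc{f_3}\bigr\|_{L^2_\Theta}.
\]
\item Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be frequencies with $\lambda_1\ge2$, and let $\tau_i$ lie in the support of the symbol of $\Pi_{\lambda_i}$. If $|\tau_1+\tau_2+\tau_3|\le\frac1{10}$, then $\lambda_3\le\frac23\lambda_1$.
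\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{rho}, a translation of $f$ by $h$ increases $\loc f$ at most by a factor $(1+|h|)^2$. This gives the first claim in (1). The function $\chi=\rho^{1/2}$ satisfies $|\chi(t+h)-\chi(t)|\lesssim(|h|+h^2)\chi(t)$. Young's inequality gives $\|[\chi,\zeta(D_t/\lambda)]f\|_{L^2_t}\lesssim\lambda^{-1}\|\chi f\|_{L^2_t}$, and the second claim follows.

In (2), translations cost at most $(1+|h|)^4$, so it suffices to treat the product $f_1f_2f_3$. We have $\|f_2\|_{L^2_\Theta}\lesssim\sqrt T\|f_2\|_X$. Since $f_3=\Pi_{\le q\mu}f_3$, the Cauchy--Schwarz inequality gives $|f_3|\lesssim\mu^{1/2}\loc{f_3}$. Finally, $\Theta\loc{f_3}^2$ takes comparable values at times differing by at most $1$. Hence $\|f_1\loc{f_3}\|_{L^2_\Theta}\lesssim\|\loc{f_1}\loc{f_3}\|_{L^2_\Theta}$.

Claim (3) is clear if $\lambda_3=1$. Otherwise all $|\tau_i|$ are at least $\lambda_3/q$, and two of the $\tau_i$ have the same sign. Thus $q\lambda_1\ge2\lambda_3/q-\frac1{10}$, which suffices.
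\end{proof}

\subsection{A div-curl estimate}

We use the following weighted form of the div-curl lemma of \cite{WZ}.

\begin{lemma}\label{divcurl}
For $i=1,2$, let $E_i,F_i\in L^\infty_t(L^1_y\cap L^\infty_y)$ satisfy $\p_tE_i+\p_yF_i=\cR_i\in L^1_\Theta$. Let $M_i=\sup_t\|E_i(t)\|_{L^1}$. Then
\[
\Bigl|\iint\Theta\,(F_1E_2-E_1F_2)\,dy\,dt\Bigr|\lesssim M_1M_2+M_1\|\cR_2\|_{L^1_\Theta}+M_2\|\cR_1\|_{L^1_\Theta}.
\]
\end{lemma}

\begin{proof}
The function $\iint_{y<y'}E_1(t,y)E_2(t,y')\,dy\,dy'$ is bounded by $M_1M_2$. Its time derivative is
\[
\int(E_1F_2-F_1E_2)\,dy+O\bigl(M_1\|\cR_2(t)\|_{L^1}+M_2\|\cR_1(t)\|_{L^1}\bigr).
\]
Multiply by $\Theta$, integrate by parts, and use $\int|\Theta'|=2$.
\end{proof}

\section{Symmetrization of system \eqref{euler}}

\subsection{The symmetric form}

In the variables \eqref{travel}, system \eqref{euler} reads
\begin{equation}\label{pu}
\sigma n(p)^2\p_tp+\p_yu=0,\qquad\p_tu+\sigma\p_yp=0,\qquad n(p)=p^{-\frac{\gamma+1}{2\gamma}} .
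\end{equation}
We introduce
\[
P=\sigma^{1/2}(p-1),\qquad U=\sigma^{-1/2}u,\qquad w=(w^+,w^-)=\tfrac1{\sqrt2}(P+U,P-U),\qquad b=\frac{\sigma'(y)}{2\sigma(y)},
\]
and
\[
\ve=\frac1{\sqrt2}\begin{pmatrix}1\\1\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\Xi=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Then $P=\ve\cdot w$, and \eqref{pu} becomes
\begin{equation}\label{sym}
\p_t\bigl(w+G(y,P)\ve\bigr)+\cH w=0,\qquad\cH=J(\p_y-b\,\Xi),
\end{equation}
where $P+G=\gamma\sigma^{1/2}(1-p^{-1/\gamma})$. Near $P=0$ all derivatives of $G$ are bounded, and
\[
G=g(y)P^2+G_3(y,P),\qquad G_3=O(P^3).
\]
The Sobolev norms of $w$ in $y$ and of $(p-1,u)$ in $x$ are equivalent. Since $b=S'(x)/(4\gamma\sigma)$, condition \eqref{UN} is equivalent, after changing $L$, to
\begin{equation}\label{mass}
m(y):=\frac1L\int_y^{y+L}b^2\ge m_0>0\qquad\text{for all }y .
\end{equation}
The operator $\cH$ is skew-adjoint, and $\|f\|_{H^k}\sim\|f\|_{L^2}+\|\cH^kf\|_{L^2}$. So the linear flow is bounded on $H^k$, uniformly in time.

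We use the classical local theory of symmetric hyperbolic systems \cite{Kato,Majda}. Data in $H^k$ give a unique maximal solution, continuous in time with values in $H^k$. It depends continuously on the data on compact time intervals. It can be continued as long as it is bounded in $W^{1,\infty}$ and its values stay in a compact part of the hyperbolicity region. Smooth sources and smooth time dependence of the coefficients are allowed.

\begin{lemma}\label{stab}
Let $a>0$ be small. Let $\tilde w$ be smooth and compactly supported in $y$, with derivatives of order at most $5$ of size $O(a)$. Suppose that $w\in C_tH^5$ and $\tilde w$ solve \eqref{sym} with right-hand sides $F=O(a)$ and $\tilde F$. As long as $\|w-\tilde w\|_{H^4}\le a$,
\[
\|(w-\tilde w)(t)\|_{H^4}\le Ce^{Cat}\Bigl(\|(w-\tilde w)(0)\|_{H^4}+\int_0^t\|F-\tilde F\|_{H^4}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $A=I+\p_PG(y,P)\,\ve\otimes\ve$, and define $\tilde A$ likewise. The difference $f=w-\tilde w$ satisfies
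\[
\p_tf+A^{-1}\cH f=A^{-1}\bigl(F-\tilde F-(A-\tilde A)\p_t\tilde w\bigr).
\]
The right-hand side is $O(\|F-\tilde F\|_{H^4}+a\|f\|_{H^4})$ in $H^4$, and $\p_tA=O(a)$. The operator $\cH^4$ has the scalar principal part $\p_y^4$, so $\|[\cH^4,A^{-1}-I]\cH f\|_{L^2}\lesssim a\|f\|_{H^4}$. Gronwall's lemma applied to $(Af,f)_{L^2}+(A\cH^4f,\cH^4f)_{L^2}$ gives the claim.
\end{proof}

\subsection{Decoupling at high frequencies}

At time frequency $\tau$, the linear part of \eqref{sym} is the differential equation
\begin{equation}\label{ode}
\p_yw=(-i\tau J+b\,\Xi)w .
\end{equation}
In the next lemma, $O(\tau^{-j})$ denotes a symbol of order $-j$, uniformly in $y$.

\begin{lemma}\label{wkb}
Let $M\ge2$. For large $|\tau|$ there is a matrix $Z(y,\tau)=I+O(\tau^{-1})$, with $Z(y,-\tau)=\overline{Z(y,\tau)}$, such that
\[
\p_yZ=(-i\tau J+b\,\Xi)Z+i(\tau+\kappa)ZJ+O(\tau^{-M}),\qquad i\kappa=\sum_{j\ge0}\kappa_j(y)(i\tau)^{-2j-1}.
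\]
The sum is finite, and the $\kappa_j$ are real and bounded. One can arrange either of the following:
\begin{enumerate}
\item[(a)] $\kappa_0=b^2/2$, and $Z=I$ at the points where $b$ vanishes to infinite order;
\item[(b)] $\kappa_0=m/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=\sum_{j=1}^Mz_j(y)(2i\tau)^{-j}$, where $z_1=-b$ and $z_{j+1}=z_j'+b\sum_{l=1}^{j-1}z_lz_{j-l}$. Then
\[
z'=2i\tau z+b(1-z^2)+O(\tau^{-M}).
\]
Hence $c=(1-|z|^2)^{-1/2}$ satisfies $c'/c=b\operatorname{Re}z+O(\tau^{-M})$. The column $Z_1=c\,(1,z)^{\mathsf T}$ therefore obeys
\[
Z_1'-(-i\tau J+b\,\Xi)Z_1=(c'/c+i\tau-bz)Z_1+O(\tau^{-M})=i(\tau-b\operatorname{Im}z)Z_1+O(\tau^{-M}).
\]
Taking $\Xi\overline{Z_1}$ as second column and $\kappa=-b\operatorname{Im}z$ gives (a).

The bounded function $\phi(y)=-L^{-1}\int_0^L(L-h)\,b(y+h)^2dh$ satisfies $\phi'=b^2-m$. Replacing $Z$ by $Ze^{i\phi J/(2\tau)}$ adds $\phi'/(2\tau)$ to $\kappa$, which gives (b).
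\end{proof}

\subsection{The characteristic form}

Let $\varrho^\pm=\sigma\int_1^pn\pm u$. By \eqref{pu},
\begin{equation}\label{riemann}
(\p_y\pm n\p_t)\varrho^\pm=b(\varrho^++\varrho^-).
\end{equation}
We write $D=\p_y+n\p_t$ for the derivative along the forward characteristics, and set
\[
\xi=\p_t\varrho^+=-n^{-1}\p_yu-\sigma\p_yp,\qquad\mathfrak h(p)=\int_1^pn^{1/2},\qquad Y=(n/\sigma)^{1/2}\xi-(\sigma^{1/2})'\mathfrak h .
\]
Differentiating \eqref{pu} gives
\begin{equation}\label{xi}
D\xi=\sigma'n\,\p_tp-n'\,\xi\,\p_tp,\qquad2\sigma n\,\p_tp=\xi+\sigma Dp .
\end{equation}
Eliminating $\p_tp$, we obtain a form of the Riccati equation of \cite{Chen,CYZ}:
\begin{equation}\label{riccati}
DY=\mathfrak a\,\bigl(Y+(\sigma^{1/2})'\mathfrak h\bigr)^2-(\sigma^{1/2})''\mathfrak h,\qquad\mathfrak a=-\frac{n'}{2\sigma^{1/2}n^{3/2}}>0 .
\end{equation}

\section{Proof of Theorem \ref{thm1}}

We assume \eqref{mass} until Subsection \ref{secii}.

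\subsection{Ansatz for the continuity argument}

Fix an integer $M\ge90/\delta$ and a frequency $N\sim\e^{-\delta/30}$. We set
\[
T=\e^{-2+\delta},\qquad\beta=\e N^3,\qquad c_\lambda=\e N^2\lambda^{-1}\min\{1,N/\lambda\}^{k-1},\qquad\Omega_\lambda=1+T\lambda^{-M}.
\]
The sequence $\lambda^kc_\lambda$ is nondecreasing, and
\begin{equation}\label{param}
\e\sqrt T\lesssim N^{-15},\quad\beta\sqrt T\lesssim N^{-12},\quad TN^{-M}\lesssim\e,\quad\sum_{\nu\ge\lambda}c_\nu\lesssim c_\lambda,\quad\sum_\mu\mu^jc_\mu\lesssim\e N^{j+1}\ \ (1<j<k).
\end{equation}

To use time frequencies we need a solution defined for all times. We therefore switch off the nonlinearity. Let $\theta(t)=\theta_0(t/T)$, where $0\le\theta_0\le1$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We consider
\begin{equation}\label{trunc}
\p_tw+\cH w=-\cN\ve,\qquad\cN=\p_t\bigl(\theta G(y,P)\bigr),\qquad\|w(0)\|_{H^k}\lesssim\e .
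\end{equation}
The ansatz is that $w\in C(\R;H^k)$ solves \eqref{trunc} and satisfies
\begin{equation}\label{ansatz}
\|w\|_{W^{1,\infty}(\R^2)}\le\beta,\qquad\|w_\lambda\|_X\le c_\lambda\quad\text{for all }\lambda .
\end{equation}

\begin{proposition}\label{apriori}
If $\e$ is small and \eqref{ansatz} holds, then it holds with $\beta/2$ and $c_\lambda/2$ in place of $\beta$ and $c_\lambda$.
\end{proposition}

This implies Theorem \ref{thm1}(i). Indeed, consider the set of $s\in[0,1]$ for which the solution with data $sw(0)$ is global and satisfies \eqref{ansatz}. It contains $0$. The equation is linear for $|t|\ge2T$, so global solutions depend continuously on $s$ in $L^\infty(\R;H^k)$. By the equation, $\p_t^kw$ depends continuously on $s$ in $X$. Hence so does $\sup_\lambda\|w_\lambda\|_X/c_\lambda$. The set is closed by the continuation criterion, and open by Proposition \ref{apriori}. So it contains $1$. Finally, \eqref{trunc} coincides with \eqref{sym} on $[0,T]$, and $\beta\ll\e^{1-\delta}$.

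From now on we assume \eqref{ansatz}. With $G_0=\int_0^PG\,dP=O(P^3)$, we have
\[
\p_t\bigl(\tfrac12|w|^2+\theta(PG-G_0)\bigr)+\p_y(PU)=-\theta'G_0 .
\]
Since $\int|\theta'|\lesssim1$ and $\beta$ is small, this gives
\begin{equation}\label{L2}
\|w\|_X\lesssim\e .
\end{equation}

\begin{lemma}\label{para}
Let $a_\lambda=\theta\,\p_PG(y,P_{\ll\lambda})$ and $Q_\lambda=\p_t\Pi_\lambda(P^2)-2P_{\ll\lambda}\p_tP_\lambda$. Then
\begin{equation}\label{paralin}
\cN_\lambda=a_\lambda\p_tP_\lambda+\theta g\,Q_\lambda+O_X\bigl((\beta^2+\beta/T)c_\lambda\bigr),
\end{equation}
\begin{equation}\label{sup}
\|w_\lambda\|_{L^\infty}\lesssim\lambda^{1/2}c_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
We first prove a commutator estimate. Let $f_\nu$ have spectrum in $[-q\nu,q\nu]$, with $\|f_\nu\|_X\lesssim c_\nu$. Let $A_\nu,A$ be bounded functions such that $|\p_t^jA_\nu|\lesssim_jK\nu^{j-1}$ for $j\ge1$, and $|A_\nu-A|\lesssim K/\lambda$ for $\nu>\lambda/4$. Then
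\begin{equation}\label{comm}
\Bigl\|\p_t\Pi_\lambda\sum_\nu A_\nu f_\nu-A\,\p_t\Pi_\lambda\sum_\nu f_\nu\Bigr\|_X\lesssim Kc_\lambda .
\end{equation}
For $\nu>\lambda/4$, we insert $|A_\nu(t-h)-A(t)|\lesssim K(|h|+\lambda^{-1})$ in the convolution defining $\p_t\Pi_\lambda$, and get a contribution $O(Kc_\nu)$. For $\nu\le\lambda/4$, we have $\Pi_\lambda f_\nu=0$, and $A_\nu$ may be replaced by $(1-\Pi_{\le\lambda/2})A_\nu=O(K\nu^{k+1}\lambda^{-k-2})$. The contribution is $O(K(\nu/\lambda)^{k+1}c_\nu)$. Summing in $\nu$ proves \eqref{comm}.

We apply \eqref{comm} three times. First, $\theta G_3=\sum A_\nu P_\nu$ with $A_\nu=\theta\int_0^1\p_PG_3(y,P_{<\nu}+sP_\nu)\,ds$. We may take $A=\theta\,\p_PG_3(y,P_{\ll\lambda})$ and $K=\beta^2$. Second, $P^2=\sum(2P_{<\nu}+P_\nu)P_\nu$. With $A=2P_{\ll\lambda}$ and $K=\beta$, we get $\|Q_\lambda\|_X\lesssim\beta c_\lambda$. Hence $\|\Pi_\lambda(P^2)\|_X\lesssim\beta c_\lambda$, where we use \eqref{L2} when $\lambda=1$. Third, we take $f_\nu=\beta^{-1}\Pi_\nu(P^2)$, $A_\nu=A=\theta$ and $K=1/T$. Together these give \eqref{paralin}.

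In particular $\|\cN_\lambda\|_X\lesssim\lambda c_\lambda$. By \eqref{trunc}, $\|\p_yw_\lambda\|_X\lesssim\lambda c_\lambda$, and \eqref{sup} follows by interpolation.
\end{proof}

The main quantity to be controlled is
\[
\Gamma=\sup_{\mu\le2\lambda/3}\frac{B(\lambda,\mu)}{(\mu+N)^3\,\Omega_\lambda^{1/2}c_\lambda c_\mu},\qquad B(\lambda,\mu)=\bigl\|\loc{w_\lambda}\loc{w_\mu}\bigr\|_{L^2_\Theta}.
\]
It is finite, because \eqref{sup} gives
\begin{equation}\label{trivial}
B(\lambda,\mu)\lesssim(T\mu)^{1/2}c_\lambda c_\mu .
\end{equation}
By Lemma \ref{lemLP}(2), whenever $\lambda_3\le\frac23\lambda_1$,
\begin{equation}\label{tri}
\|\cL(w_{\lambda_1},w_{\lambda_2},w_{\lambda_3})\|_{L^1_\Theta}\lesssim\Gamma\sqrt T\,\Omega_{\lambda_1}^{1/2}\lambda_3^{1/2}(\lambda_3+N)^3c_{\lambda_1}c_{\lambda_2}c_{\lambda_3}.
\end{equation}

\subsection{The balance laws}

Let $\lambda_0$ be a large constant. For $\lambda\ge\lambda_0$, we set $W_\lambda=(W_\lambda^+,W_\lambda^-)=Z^{-1}(y,D_t)w_\lambda$, with $Z$ from Lemma \ref{wkb}(b). This function is real valued, and $W_\lambda=w_\lambda+\lambda^{-1}\cL(w_\lambda)$. In particular $\loc{W_\lambda}\sim\loc{w_\lambda}$.

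\begin{proposition}[High frequencies]\label{high}
For $\lambda\ge\lambda_0$, there are balance laws $\p_tE_\lambda^\pm+\p_yF_\lambda^\pm=\cR_\lambda^\pm$, with $E^\pm_\lambda$ and $F^\pm_\lambda$ of the form $\cL(w_\lambda,w_\lambda)$, such that
\begin{gather}
E_\lambda^++E_\lambda^-=|w_\lambda|^2+(\lambda^{-1}+\beta)\cL(w_\lambda,w_\lambda),\label{h1}\\
\|\cR_\lambda^\pm\|_{L^1_\Theta}\lesssim\bigl(N^{-9}(1+\Gamma)\Omega_\lambda+T\lambda^{-M}\bigr)c_\lambda^2,\label{h2}\\
\rho*E_\lambda^\pm=(1+d_\lambda^\pm)\loc{W_\lambda^\pm}^2+O(\beta)\loc{w_\lambda}^2,\qquad\rho*F_\lambda^\pm=\pm\loc{W_\lambda^\pm}^2+O(\beta)\loc{w_\lambda}^2,\label{h3}
\end{gather}
where $0.9\,m(y)\le2\lambda^2d_\lambda^\pm(t,y)\le1.1\,m(y)$.
\end{proposition}

\begin{proof}
We drop the index $\lambda$ from $W$ and $a$.

{\bf Step 1. The error terms.} Consider a sum of the form
\begin{equation}\label{adm}
\sum_{\lambda_1\ge\lambda,\ \lambda_2\sim\lambda_1,\ \lambda_3\le2\lambda_1/3}\lambda_3\,\cL(w_{\lambda_1},w_{\lambda_2},w_{\lambda_3}).
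\end{equation}
By \eqref{tri}, \eqref{param} and $k>9/2$, its norm in $L^1_\Theta$ is
\[
\lesssim\Gamma\sqrt T\,\Omega_\lambda c_\lambda^2\sum_\mu\mu^{3/2}(\mu+N)^3c_\mu\lesssim\e\sqrt T\,N^{11/2}\,\Gamma\Omega_\lambda c_\lambda^2\lesssim N^{-9}\Gamma\Omega_\lambda c_\lambda^2 .
\]
Since $\p_yP=bP-\p_tU$, the function $a^*=|a|+|\p_ta|+|\p_ya|$ is bounded by $\sum_{\mu\le\lambda/4}\mu\,\cL(w_\mu)$. So $\cL(a^*,w_\lambda,w_\lambda)$ has the form \eqref{adm}. Next,
\[
Q_\lambda=2\sum_{\mu\le\lambda/4<\nu}[\p_t\Pi_\lambda,P_\mu]P_\nu+\sum_{\mu,\nu>\lambda/4}\p_t\Pi_\lambda(P_\mu P_\nu).
\]
Each commutator equals $\cL(\p_tP_\mu,P_\nu)=\mu\,\cL(w_\mu,w_\nu)$, and vanishes unless $\nu\sim\lambda$. For a nonzero term of the second sum, let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the rearrangement of $\lambda,\mu,\nu$. Then $\lambda_3\sim\lambda$ and $\lambda_2\sim\lambda_1$, and $\lambda_3\le\frac23\lambda_1$ by Lemma \ref{lemLP}(3). So $\cL(w_\lambda,Q_\lambda)$ also has the form \eqref{adm}.

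We denote by $\mathrm{Err}$ any expression
\[
\cL(a^*,w_\lambda)+\cL(Q_\lambda)+O_X\bigl((\beta^2+\beta/T+\lambda^{-M})c_\lambda\bigr).
\]
Since $T\beta^2+\beta\lesssim N^{-12}$, we have shown that $\cL(w_\lambda)\,\mathrm{Err}$ obeys the bound \eqref{h2}.

{\bf Step 2. Diagonalization.} By \eqref{trunc} and Lemma \ref{wkb},
\[
\p_yW+J\bigl(\p_t+i\kappa(y,D_t)\bigr)W=-Z^{-1}(y,D_t)(\cN_\lambda J\ve)+\lambda^{-M}\cL(w_\lambda).
\]
The operator $Z^{-1}-I$ contributes $\lambda^{-1}\cL(\cN_\lambda)$, which is an $\mathrm{Err}$ by \eqref{paralin}. Also $\p_tP_\lambda=\ve\cdot\p_tW+\cL(w_\lambda)$. Using \eqref{paralin} again,
\[
\p_yW+J(I+a\,\ve\otimes\ve)\p_tW+iJ\kappa(y,D_t)W=\mathrm{Err}.
\]
The matrix $J(I+a\,\ve\otimes\ve)$ has eigenvalues $\pm\sqrt{1+a}$. Choose left eigenvectors $l^\pm(a)$, smooth in $a$, with $l^+(0)=(1,0)$ and $l^-(0)=(0,1)$. The unknowns $V^\pm=l^\pm(a)W=W^\pm+O(a)W$ satisfy
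\begin{equation}\label{V}
\sqrt{1+a}\,\p_tV^\pm\pm\p_yV^\pm+\sum_j\kappa_j\,\p_t^{-2j-1}W^\pm=\mathrm{Err}.
\end{equation}

{\bf Step 3. The densities.} A telescoping sum shows that $2W^\pm\sum_j\kappa_j\p_t^{-2j-1}W^\pm=\p_tK^\pm$, where
\[
K^\pm=\sum_j\kappa_j\sum_{l=1}^{2j+1}(-1)^{l-1}\,(\p_t^{-l}W^\pm)(\p_t^{\,l-2j-2}W^\pm).
\]
Multiplying \eqref{V} by $2V^\pm$, we obtain balance laws with
\[
E_\lambda^\pm=\sqrt{1+a}\,(V^\pm)^2+K^\pm,\qquad F_\lambda^\pm=\pm(V^\pm)^2,\qquad\cR_\lambda^\pm=\cL(w_\lambda)\,\mathrm{Err}.
\]
As $a=O(\beta)$, this proves \eqref{h1} and \eqref{h2}. Moreover
\[
\rho*K^\pm=\tfrac m2\loc{\p_t^{-1}W^\pm}^2+O(\lambda^{-4})\loc{W^\pm}^2 .
\]
We apply Lemma \ref{lemLP}(1) with two functions $\zeta$, bounded by $q^2$, which equal $1/\tau$ and $\tau$ for $1/q\le|\tau|\le q$. For $\lambda_0$ large, it gives
\[
0.95\,\loc{W^\pm}^2\le\lambda^2\loc{\p_t^{-1}W^\pm}^2\le1.05\,\loc{W^\pm}^2 .
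\]
Since $m\ge m_0$, \eqref{h3} follows.
\end{proof}

For the low frequencies we also average in space. We write $\langle f\rangle(t,y)=L^{-1}\int_y^{y+L}f(t,y')\,dy'$.

\begin{proposition}[Low frequencies]\label{low}
Let $\lambda_0\le\mu\le N$ and $A_\mu=\langle\loc{w_{\le\mu}}^2\rangle^{1/2}$. Then $\loc{w_{\le\mu}}\lesssim A_\mu+\beta^2$. Moreover, there is a balance law $\p_tE+\p_yF=\cR$ with
\[
|E|+|F|\lesssim A_\mu^2,\qquad E-|F|\ge c\mu^{-2}A_\mu^2-C\beta^4,\qquad\|\cR\|_{L^1_\Theta}\lesssim(1+\Gamma)\Omega_\mu\e^2 .
\]
\end{proposition}

\begin{proof}
The function $f=w_{\le\mu}$ satisfies
\begin{equation}\label{loweq}
\p_yf^\pm=\mp\p_tf^\pm+bf^\mp\mp\tfrac1{\sqrt2}\cN_{\le\mu},\qquad|\cN_{\le\mu}|\lesssim\beta^2 .
\end{equation}

{\bf Step 1. The balance law.} We start from
\begin{equation}\label{lowlaw}
\p_t|f|^2+\p_y\bigl((f^+)^2-(f^-)^2\bigr)=-2P_{\le\mu}\cN_{\le\mu}.
\end{equation}
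Call a term negligible if it is $O((\beta^2+\beta/T)\e^2)$ in $L^\infty_tL^1_y$. Such a term is $O(\e^2)$ in $L^1_\Theta$. By \eqref{L2}, the contribution of $G_3$ is negligible. Since $\theta'=O(1/T)$, so are the commutators of $\theta$ with $\p_t\Pi_{\le\mu}$ and with convolution by $\rho$. Up to negligible terms, the convolution of the right-hand side of \eqref{lowlaw} with $\rho$ is therefore
\[
-2\theta g\,\rho*\bigl(P_{\le\mu}\,\p_t\Pi_{\le\mu}(P^2)\bigr).
\]
We decompose the three factors $P$ in frequencies. The terms with all three frequencies at most $\mu/4$ add up to $-\frac43\theta g\,\p_t\rho*(P_{\ll\mu}^3)$. The others have the form $\mu\,\cL(w_{\lambda_1},w_{\lambda_2},w_{\lambda_3})$, with $\lambda_1\ge\lambda_2\ge\lambda_3$ and $\lambda_1>\mu/4$. The spectrum of $\rho$ lies in $[-\frac1{10},\frac1{10}]$, so they vanish unless $\lambda_3\le\frac23\lambda_1$, by Lemma \ref{lemLP}(3). By \eqref{tri}, their sum has norm
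\[
\lesssim N\,\Gamma\sqrt T\,\Omega_\mu(\e N^2)^2\,\e N^5\lesssim\Gamma\Omega_\mu\e^2
\]
in $L^1_\Theta$. So the bound on $\cR$ holds for
\[
E=\bigl\langle\loc f^2+\tfrac43\theta g\,\rho*(P_{\ll\mu}^3)\bigr\rangle,\qquad F=\bigl\langle\loc{f^+}^2-\loc{f^-}^2\bigr\rangle .
\]
Since $P_{\ll\mu}=\cL(f)$ and $P_{\ll\mu}=O(\beta)$, we have
\begin{equation}\label{EF}
E\pm F=2\langle\loc{f^\pm}^2\rangle+O(\beta)A_\mu^2 .
\end{equation}

{\bf Step 2. Each component controls the other.} By \eqref{loweq}, an integration by parts in $t$, and $|\rho'|\le4\rho$, we have $|\p_y\loc f^2|\lesssim\loc f^2+\beta^4$. Fix $(t,y)$. Gronwall's lemma gives, for $y'\in[y,y+L]$,
\begin{equation}\label{harnack}
\loc f(t,y')\lesssim A_\mu(t,y)+\beta^2,\qquad A_\mu(t,y)\lesssim\loc f(t,y')+\beta^2 .
\end{equation}
Let $\zeta\ge0$ be a translate of a fixed cutoff, supported in $(y,y+L)$ and equal to $1$ on so much of this interval that $\int\zeta b^2\ge Lm_0/2$. Put $A_-^2=\langle\loc{f^-}^2\rangle$. By \eqref{harnack},
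\[
A_\mu^2\lesssim\int\zeta b^2\loc{f^+}^2dy'+A_-^2+\beta^4 .
\]
By \eqref{loweq}, $bf^+=\p_yf^--\p_tf^-+O(\beta^2)$. We multiply by $\zeta bf^+$, convolve with $\rho$, and integrate in $y'$, moving $\p_y$ onto $\zeta bf^+$. We have $\loc{\p_tf^\pm}\lesssim\mu\loc{f^\pm}$, and $\loc{\p_yf^+}\lesssim\mu\loc f+\beta^2$ by \eqref{loweq}. Hence
\[
\int\zeta b^2\loc{f^+}^2dy'\lesssim\mu A_-A_\mu+\beta^2A_\mu .
\]
It follows that $A_\mu^2\lesssim\mu^2\langle\loc{f^-}^2\rangle+\beta^4$. The same argument applies with $f^+$ and $f^-$ exchanged. We conclude by \eqref{EF}, since $\beta\ll N^{-2}$.
\end{proof}

\subsection{The bilinear estimate}

\begin{proposition}\label{bil}
One has $\Gamma\lesssim1$.
\end{proposition}

\begin{proof}
Let $\mu\le\frac23\lambda$. We shall prove
\begin{equation}\label{goal}
B(\lambda,\mu)^2\lesssim(1+\Gamma)(\mu+N)^6\,\Omega_\lambda c_\lambda^2c_\mu^2 .
\end{equation}
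Then $\Gamma^2\lesssim1+\Gamma$, and the claim follows since $\Gamma$ is finite.

Let $C_0\ge2\lambda_0$ be a large constant. If $\lambda\le C_0^2$, then $T\lesssim\Omega_\lambda$. If $\beta\mu^2\ge1/C_0$, then $\sqrt T\lesssim1/\beta\lesssim\mu^2$. In both cases \eqref{goal} follows from \eqref{trivial}. So we assume $\lambda>C_0^2$ and $\beta\mu^2<1/C_0$. Let $\nu$ be the largest frequency not exceeding $\min\{N,\lambda/C_0\}$. Then $\nu\ge\lambda_0$, and $\Omega_\nu\lesssim\Omega_\lambda$ by \eqref{param}.

{\it Case 1: $\mu\ge\nu$.} We use the laws of Proposition \ref{high} at frequencies $\lambda$ and $\mu$, convolved with $\rho$. For signs $\iota,\iota'$, \eqref{h3} gives
\begin{multline*}
\iota\bigl[(\rho*F_\lambda^\iota)(\rho*E_\mu^{\iota'})-(\rho*E_\lambda^\iota)(\rho*F_\mu^{\iota'})\bigr]\\
=\bigl[1+d_\mu^{\iota'}-\iota\iota'(1+d_\lambda^\iota)\bigr]\loc{W_\lambda^\iota}^2\loc{W_\mu^{\iota'}}^2+O(\beta)\loc{w_\lambda}^2\loc{w_\mu}^2 .
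\end{multline*}
The bracket on the right is at least
\[
d_\mu^{\iota'}-d_\lambda^\iota\ge\frac{m_0}{2\mu^2}\Bigl(0.9-1.1\cdot\frac49\Bigr)\gtrsim\mu^{-2}.
\]
We sum over the four pairs of signs. The $O(\beta)$ terms are absorbed if $C_0$ is large. Lemma \ref{divcurl}, \eqref{h2} and $\Omega_\mu\le\Omega_\nu\lesssim\Omega_\lambda$ then give
\[
\mu^{-2}B(\lambda,\mu)^2\lesssim(1+\Gamma)\Omega_\lambda c_\lambda^2c_\mu^2 .
\]

{\it Case 2: $\mu<\nu$.} Let $E,F$ be given by Proposition \ref{low} at frequency $\nu$. By \eqref{h3},
\[
\sum_\pm\pm\bigl[(\rho*F_\lambda^\pm)E-(\rho*E_\lambda^\pm)F\bigr]=\sum_\pm\loc{W_\lambda^\pm}^2(E\mp F)+O(\lambda^{-2}+\beta)\loc{w_\lambda}^2A_\nu^2 .
\]
Since $\lambda\ge C_0\nu$ and $\beta\ll N^{-2}$, this is at least $\loc{w_\lambda}^2(c\nu^{-2}A_\nu^2-C\beta^4)$. Also $\loc{w_\mu}\lesssim\loc{w_{\le\nu}}\lesssim A_\nu+\beta^2$, and $\|E(t)\|_{L^1}\lesssim\e^2$ by \eqref{L2}. Lemma \ref{divcurl} yields
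\[
\nu^{-2}B(\lambda,\mu)^2\lesssim(1+\Gamma)\Omega_\lambda c_\lambda^2\e^2+\beta^4Tc_\lambda^2 .
\]
As $\beta^4T\lesssim\e^2\le c_\mu^2$ and $\nu\le N$, we obtain \eqref{goal}.
\end{proof}

\subsection{The a priori estimates}

\begin{proof}[Proof of Proposition \ref{apriori}]
By \eqref{sup} and \eqref{param}, $|w|+|\p_tw|\lesssim\sum\lambda^{3/2}c_\lambda\lesssim N^{-1/2}\beta$. The equation gives the same bound for $\p_yw$. For $\lambda\le N$, \eqref{L2} gives $\|w_\lambda\|_X\lesssim\e\le c_\lambda/N$.

Now let $\lambda>N$. The local theory gives $\|\p_t^jw(t)\|_{L^2}\lesssim\e$ for $|t|\le1$ and $j\le k$. With \eqref{L2} and the rapid decay of the kernel of $\Pi_\lambda$, this implies
\[
\|w_\lambda(0)\|_{L^2}\lesssim\e\lambda^{-k}\le c_\lambda/N .
\]
We integrate the two laws of Proposition \ref{high}. By \eqref{h1}, \eqref{h2}, \eqref{param} and Proposition \ref{bil},
\[
\|w_\lambda(t)\|_{L^2}^2\lesssim N^{-1}c_\lambda^2\qquad\text{for }|t|\le3T .
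\]
Finally, $\theta G$ vanishes for $|t|\ge2T$. So $\|\cN_\lambda(t)\|_{L^2}\lesssim\e\lambda^{-k}(|t|-2T)^{-2}$ for $|t|\ge3T$. Since $\cH$ is skew-adjoint, the last displayed bound extends to all $t$. As $N\to\infty$ when $\e\to0$, the proposition follows.
\end{proof}

\subsection{Profiles which are not uniformly non-constant}\label{secii}

We now prove Theorem \ref{thm1}(ii). The lower bound follows from Lemma \ref{stab}, with $\tilde w=0$ and $a$ a large multiple of $\e$.

If \eqref{UN} fails, there are intervals $I_j=[y_j-j,y_j+j]$ with $\int_{I_j}b^2\to0$. By interpolation, $\sigma'$ and $\sigma''$ tend to zero uniformly on $I_j$. Take the data $p=1$, $u=\e\zeta(y-y_j)$, where $\zeta\in C_c^\infty$ is a fixed nonzero function, small enough for \eqref{data} to hold. Then $Y(0,\cdot)\ge c\e$ at some point.

Fix $\e$, and suppose that the solution exists on $[0,C/\e]$. While $|p-1|\le\frac12$, the speeds are bounded. So for large $j$ the perturbation stays supported in $I_j$, and \eqref{riemann} gives $|p-1|\lesssim\e$. This bound therefore holds on the whole time interval. By \eqref{riccati}, along forward characteristics,
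\[
\frac{dY}{dt}\ge c'Y^2-o(1)\qquad\text{as }j\to\infty .
\]
For large $j$, $Y$ blows up by the time $2/(cc'\e)$. This is a contradiction if $C>2/(cc')$. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{A resonant Bloch wave}

Let $\sigma=\sigma_\varpi$, and let $\mathcal M(\tau)$ be the monodromy matrix of \eqref{ode} over $[0,\varpi]$.

\begin{lemma}\label{bloch}
For all but countably many $\varpi>1$, there is $\omega>0$ with the following properties.
\begin{enumerate}
\item The number $e^{-i\omega\varpi}$ is a simple eigenvalue of $\mathcal M(\omega)$.
\item For every integer $l\ge2$, $e^{-il\omega\varpi}$ is not an eigenvalue of $\mathcal M(l\omega)$.
\item The solution $\mathfrak w$ of \eqref{ode}, with $\tau=\omega$, issued from an eigenvector in (1) satisfies
\[
\mathcal C:=\int_0^\varpi\sigma^{-1/2}(\mathfrak w^++\mathfrak w^-)\,e^{i\omega y}dy\ne0 .
\]
\end{enumerate}
\end{lemma}

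\begin{proof}
Equation \eqref{ode} is trace free and invariant under $w\mapsto\Xi\bar w$, and $b=0$ on $[1,\varpi]$. Hence
\[
\mathcal M(\tau)=e^{-i\tau\varpi J}\begin{pmatrix}\alpha_1&\alpha_2\\\bar\alpha_2&\bar\alpha_1\end{pmatrix},\qquad|\alpha_1|^2-|\alpha_2|^2=1 .
\]
The functions $\alpha_i(\tau)$ do not depend on $\varpi$, and extend to entire functions of exponential type. Let $m_1=\int_0^1b^2>0$. Lemma \ref{wkb}(a) gives
\[
\alpha_1(\tau)=e^{im_1/(2\tau)}+O(\tau^{-3}).
\]
So on some half-line $(\tau_1,\infty)$ we can write $\alpha_1-1=i|\alpha_1-1|e^{i\vartheta}\neq0$, where $\vartheta\in(0,1)$ is real analytic and
\[
\vartheta(\tau)=\frac{m_1}{4\tau}+O(\tau^{-2}).
\]
We also have $\alpha_2\not\equiv0$. Otherwise $\alpha_1(\tau)\overline{\alpha_1(\bar\tau)}\equiv1$. Then $\alpha_1$ has no zeros and is the exponential of an affine function, which contradicts its asymptotics.

As $\det\mathcal M=1$, the number $e^{-i\tau\varpi}$ is an eigenvalue of $\mathcal M(\tau)$ exactly when $\operatorname{Re}((\alpha_1-1)e^{-i\tau\varpi})=0$. For $\tau>\tau_1$, this means $\tau\varpi-\vartheta(\tau)\in\pi\Z$. For every $\varpi$ and every large integer $j$, there is $\omega>\tau_1$ with
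\begin{equation}\label{res}
\omega\varpi=\vartheta(\omega)+2\pi j .
\end{equation}
Then (1) holds, because the eigenvalues are $e^{\pm i\vartheta(\omega)}$.

Property (2) fails only if $l\vartheta(\omega)-\vartheta(l\omega)\in\pi\Z$ for some $l\ge2$. This analytic function of $\omega$ is asymptotic to $(l-l^{-1})m_1/(4\omega)$, so it is not constant. Thus (2) excludes countably many $\omega$.

An eigenvector in (1) is $\mathfrak w(0)=(\alpha_2,1-\alpha_1)$. On $[1,\varpi]$ we then have $\mathfrak w=(\alpha_2e^{-i\omega y},\alpha_3e^{i\omega y})$, where $\alpha_3(\omega)$ is analytic and independent of $\varpi$. Integrating and using \eqref{res}, we get
\[
\mathcal C=\mathcal C_0(\omega)+2\pi j\,\alpha_2(\omega)/\omega,
\]
where $\mathcal C_0$ is analytic and independent of $j$ and $\varpi$. Since $\alpha_2\not\equiv0$, this function vanishes identically for at most one $j$, which we avoid. For each other $j$ it has countably many zeros.

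Altogether we have excluded countably many pairs $(j,\omega)$. By \eqref{res}, they correspond to countably many $\varpi$.
\end{proof}

Fix such $\varpi$ and $\omega$, and let $w_1=\operatorname{Re}(e^{i\omega t}\mathfrak w(y))$. Its pressure has the form
\[
\sigma^{-1/2}\ve\cdot w_1=f\bigl(y,\omega(t-y)\bigr),
\]
where $f(y,\psi)$ is $\varpi$-periodic in $y$. By (3), we can multiply $\mathfrak w$ by a complex constant so that
\begin{equation}\label{mean}
\frac1\varpi\int_0^\varpi f(y,\psi)\,dy=\sin\psi .
\end{equation}

\subsection{The compressing wave train}

Let
\[
\ell=C_*a^{-1}\log(1/a).
\]
The constant $C_*$ will be fixed later, and $a$ is small in terms of $C_*$. Implicit constants do not depend on $C_*$. After a translation, we may assume $\sigma=\sigma_\varpi$ on $[-6\ell,6\ell]$.

\begin{proposition}\label{pump}
There is a smooth function $w^0$ on $[0,\ell]\times\R$, with $w^0(0)\in C_c^\infty$ and $\|w^0(0)\|_{H^k}\lesssim a\sqrt\ell$, which has the following properties. For $|y|<4\ell$ it solves \eqref{sym}, and its derivatives of order at most $2$ are $O(a)$. If $y_0(t)$ is its forward characteristic from the origin and
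\[
I(t)=-\int_0^t\Bigl(\frac{n'(p^0)}{n(p^0)}\,\p_tp^0\Bigr)(s,y_0(s))\,ds,
\]
then, for a constant $c>0$,
\begin{equation}\label{compress}
I(t)-I(t')\ge ca(t-t')-Ca\qquad\text{for }0\le t'\le t\le\ell .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. An approximate solution.} We look for $w^{\rm app}=\sum_{j=1}^{j_0}a^jw_j$. We require $w_j$ to be a real finite sum of terms $y^re^{il\omega(t-y)}F(y)$, with $F$ smooth and $\varpi$-periodic, and
\[
l\ne0,\qquad l\equiv j\ (\mathrm{mod}\ 2),\qquad r\le(j-1)/2 .
\]
This holds for $w_1$. For $j\ge2$, the source in the equation for $(\p_t+\cH)w_j$ is the time derivative of a sum of products of at least two earlier terms, with periodic coefficients. It therefore has the same form, with $r\le(j-2)/2$. The time derivative removes the harmonic $l=0$.

For $|l|\ge2$, Lemma \ref{bloch}(2) says that the differential operator acting on $F$ is invertible on periodic functions. We solve by descending induction on $r$, without raising the degree. For $|l|=1$, Lemma \ref{bloch}(1) and Floquet's theorem reduce the operator to a diagonal one with constant coefficients. So the degree rises by at most one. This happens only for odd $j$, and then the source has $r\le(j-3)/2$. The induction is complete.

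For $|y|\le6\ell$ and $a$ small in terms of $j_0$ and $C_*$, we obtain $w^{\rm app}=aw_1+O(a^{3/2})$. The residual $R$ of $w^{\rm app}$ in \eqref{sym} is $O(a^{j_0/3})$. Both bounds hold with any fixed number of derivatives.

{\bf Step 2. An exact solution.} Let $\chi$ be a cutoff equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. Let $\tilde w=\chi(y/\ell)w^{\rm app}$, and let $\tilde F$ be its residual. The function $F=\tilde F-\chi(y/\ell)R$ is $O(a)$ and vanishes for $|y|<4\ell$. Let $w^0$ solve \eqref{sym} with right-hand side $F$ and data $\tilde w(0)$. We have $e^{Ca\ell}=a^{-CC_*}$. If $j_0$ is large in terms of $C_*$, Lemma \ref{stab} shows that $w^0$ exists on $[0,\ell]$ and $\|w^0-\tilde w\|_{H^4}\le a^2$. Time derivatives are estimated from the equation. For $|y|<4\ell$, we get the stated bounds and
\[
p^0=1+af\bigl(y,\omega(t-y)\bigr)+O(a^{3/2})\qquad\text{in }C^1 .
\]

{\bf Step 3. The characteristic stays in phase.} We parametrize the characteristic by $y$, so that $dt/dy=n(p^0)$. Set $\psi=\omega(t-y)$ and $\omega_1=-n'(1)\,\omega>0$. Then
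\[
\psi'=-\omega_1af(y,\psi)+O(a^{3/2}),\qquad\psi(0)=0 .
\]
By \eqref{mean}, the function $f_1(y,\psi)=\int_0^y(f(y',\psi)-\sin\psi)\,dy'$ is periodic in $y$. So $\tilde\psi=\psi+\omega_1af_1(y,\psi)$ satisfies
\[
\tilde\psi'=-\omega_1a\sin\tilde\psi+O(a^{3/2}),\qquad\tilde\psi(0)=0 .
\]
It follows that $\tilde\psi$ and $\psi$ remain $O(a^{1/2})$. Therefore
\[
\frac{dI}{dy}=-n'(p^0)\,\p_tp^0=\omega_1a\,\p_\psi f(y,0)+O(a^{3/2}).
\]
The periodic function $\p_\psi f(\cdot,0)$ has mean $1$, and \eqref{compress} follows.
\end{proof}

We need two consequences of \eqref{compress}. A superscript $0$ refers to $w^0$, and the next two integrals are taken along $y_0$. Define
\[
\Lambda(t)=\exp\int_0^t\frac{2\mathfrak a^0}{n^0}\bigl(Y^0+(\sigma^{1/2})'\mathfrak h^0\bigr)ds,\qquad\mathcal J(t)=\exp\int_0^t\p_y\Bigl(\frac1{n^0}\Bigr)ds .
\]
By \eqref{xi}, $\Lambda=e^{2I}n^0/n^0|_{t=0}$. Since $\p_yp^0=Dp^0-n^0\p_tp^0$, we also have $\mathcal J=e^{-I}n^0|_{t=0}/n^0$. Hence, for $t'\le t$,
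\begin{equation}\label{Lam}
\Lambda(t)\ge\tfrac12e^{ca(t-t')}\Lambda(t'),\qquad\mathcal J(t)\le2\mathcal J(t').
\end{equation}

\subsection{Breakdown}

Fix $\zeta\in C_c^\infty(-1,0)$ with $\min\zeta'=-1$ and $\max\zeta'\le\frac12$. Let $d=\ell^{-C_1-3}$, where $C_1$ will be fixed below. Let $(p,u)$ be the solution of \eqref{pu} with data
\begin{equation}\label{probe}
p(0,y)=p^0(0,y),\qquad u(0,y)=u^0(0,y)+d^{k+1}\zeta(y/d).
\end{equation}
We suppose that it exists on $[0,\ell]$, and derive a contradiction.

By uniqueness in domains of determinacy, it coincides with $(p^0,u^0)$ for $y_0(t)\le y<4\ell-2t$. Let $y_1(t)$ be its forward characteristic from $-d$. We work in the strip
\[
\Sigma_t=\{(s,y):0\le s\le t,\ y_1(s)\le y\le y_0(s)\}.
\]
We set $z=(Y-Y^0)/\Lambda$ and
\[
\fm(t)=\max_{\Sigma_t}|z|,\qquad\Delta(t)=\max_{[0,t]}(y_0-y_1),\qquad\mathfrak d(t)=\max_{\Sigma_t}\sum_\pm|\varrho^\pm-\varrho^{0,\pm}| .
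\]
Since $\sigma=1$ on $[-d,0]$, we have $z(0,y)=-(1+O(a))d^k\zeta'(y/d)$. In particular $\fm(0)\sim d^k$. Let $t_*\le\ell$ be the largest time such that, on $[0,t_*]$,
\begin{equation}\label{boot}
\Delta\le\ell^{-2},\qquad\mathfrak d\le a,\qquad\Lambda\fm\le1 .
\end{equation}

{\bf Step 1. The undifferentiated variables.} Take a point of $\Sigma_t$, with $t\le t_*$. Follow towards the past either the line $y=\mathrm{const}$ or the characteristic of speed $-1/n$. Both curves stay in $\Sigma_t$ until, after a time $O(\Delta)$, they reach $y=y_0(s)$ or $s=0$.

On the first curve, $\p_t(\varrho^+-\varrho^{0,+})=\xi-\xi^0$. By the definition of $Y$ and \eqref{Lam}, this is $O(\Lambda(t)\fm(t)+\mathfrak d(t))$. On the second curve, \eqref{riemann} shows that the derivative of $\varrho^--\varrho^{0,-}$ is $O(\mathfrak d(t))$. Thus $\mathfrak d\lesssim d^{k+1}+\Delta(\Lambda\fm+\mathfrak d)$. Since $\Delta\ge d$, we get
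\begin{equation}\label{dbound}
\mathfrak d\lesssim\Delta\Lambda\fm\le\ell^{-2}\ll a .
\end{equation}

{\bf Step 2. Growth of the gradient.} We subtract the equations \eqref{riccati} for the two solutions. Replacing $p$ by $p^0$ in the coefficients, and in the vector field acting on $Y^0$, costs $O(\mathfrak d)$. Evaluating the coefficient of the linear term at $y_0(t)$ costs $O(\Delta|Y-Y^0|)$. By \eqref{dbound}, along the forward characteristics in the strip,
\begin{equation}\label{zode}
\frac{dz}{dt}=\frac{\mathfrak a^0}{n^0}\Lambda z^2+O\bigl(\ell^{-2}\fm(t)\bigr),\qquad\frac{\mathfrak a^0}{n^0}\sim1 .
\end{equation}
The integral of the error up to time $t$ is at most $\fm(t)/10$. Hence $z\ge-\frac23\fm(0)-\frac1{10}\fm(t)>-\fm(t)$ on $\Sigma_t$. So $\fm(t)$ is attained at a point where $z>0$.

Let $0=t_0<\dots<t_r\le t_*$ be the first times at which $\fm=2^i\fm(0)$, and put $t_{r+1}=t_*$. Follow a characteristic with $z(t_i)=\fm(t_i)$. On $[t_i,t_{i+1}]$ it satisfies $\frac12\fm(t_i)\le z\le2\fm(t_i)$. Integrating \eqref{zode}, we find
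\begin{equation}\label{doubling}
2^i\fm(0)\int_{t_i}^{t_{i+1}}\Lambda\lesssim1,\qquad\text{and therefore}\qquad\fm(0)\int_0^{t_*}\Lambda\lesssim1 .
\end{equation}
If $r\ge1$, we also integrate \eqref{zode} over $[0,t_1]$, along a characteristic with $z(t_1)=2\fm(0)$. This gives $1\lesssim\fm(0)\int_0^{t_1}\Lambda\lesssim\ell\,\fm(0)\Lambda(t_*)$. Since $2^r\fm(0)\Lambda(t_*)\le1$, we get $2^r\lesssim\ell$. In all cases, \eqref{doubling} yields
\begin{equation}\label{intLm}
\int_0^{t_*}\Lambda\fm\lesssim r+1\lesssim\log\ell .
\end{equation}

{\bf Step 3. The strip stays thin.} We have
\[
(y_0-y_1)'=\frac{\mathcal J'}{\mathcal J}(y_0-y_1)+O(\Delta^2+\mathfrak d).
\]
By \eqref{Lam} and \eqref{dbound}, $\Delta(t)\le2d+C\int_0^t(\ell^{-2}+\Lambda\fm)\Delta$. Gronwall's lemma and \eqref{intLm} give $\Delta(t_*)\le d\,\ell^{C_1}$, with a constant $C_1$ independent of $d$ and $C_*$. This is our choice of $C_1$, so that $\Delta(t_*)\le\ell^{-3}$.

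By \eqref{Lam} and \eqref{doubling}, $e^{cat_*}\lesssim d^{-k}$. Since $\log\ell\le2\log(1/a)$, we can fix $C_*$ so large that $t_*\le\ell/2$. The first two inequalities of \eqref{boot} are strict at $t_*$. Consequently $\Lambda(t_*)\fm(t_*)=1$.

{\bf Step 4. Conclusion.} Follow up to time $t_*$ the characteristic on which $\fm(t_*)$ is attained. By \eqref{zode}, it satisfies $Y-Y^0\ge0.9$ at that time, and so $Y\ge0.8$.

The variables $\varrho^\pm$ are $O(a)$ in $\Sigma_{t_*}$ and on the curve $y_0$. Characteristics of either family, followed backward from a later point of the strip, reach one of these two sets. By \eqref{riemann}, $\varrho^\pm$ remain $O(a)$ in the strip for any fixed time after $t_*$. So \eqref{riccati} gives $dY/dt\ge cY^2$ on our characteristic. Hence $Y$ blows up by the time $t_*+2/c<\ell$, which is the desired contradiction.

The data \eqref{probe} have $H^k$ norm $O(a\sqrt\ell+d^{3/2})$. We choose $a$ such that $C_*a\log(1/a)=c_0\e^2$, with $c_0>0$ a small constant. Then \eqref{data} holds, and
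\[
T_k(\e)\le\ell\le C_k\,\e^{-2}\log^2(1/\e).
\]
This proves Theorem \ref{thm2}. \qed

\end{document}
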